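\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={155mm,235mm},centering]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MB}{M_{\rm B}}
\newcommand{\cE}{\mathcal E}
\newcommand{\ol}{\overline}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Rational variations of Hodge structure and support loci]{Rational variations of Hodge structure and cohomological support loci of higher rank}
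\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
The purpose of this article is to establish, for local systems of arbitrary rank, a counterpart of the fact that cohomological support loci contain torsion points. We show that their components contain direct factors of \emph{rational} variations of Hodge structure, and that this becomes false for \emph{integral} ones. We first recall the context and state the results, and then describe the ideas of the proofs.
\smallskip

Let $X$ be a compact K\"ahler manifold, and let $\MB(X,r)$ be the affine variety of semisimple complex local systems of rank $r$ on $X$. We are interested in the algebraic subsets
\begin{equation}\label{loci}
\Sigma^i_k(X,r):=\{V\in \MB(X,r)\mid \dim H^i(X,V)\geq k\}.
\end{equation}
For $r=1$ their components are translates of subtori by torsion characters. This goes back to Green--Lazarsfeld \cite{GL91}; the torsion property is due to Simpson \cite{Sim93} and, in the K\"ahler case, to Wang \cite{Wan16}. Open varieties were treated by Budur--Wang \cite{BW15,BW20a}, and Cao--Deng--Hacon--P\u aun \cite{CDHP25} derived the linearity of these loci from a $\partial\bar\partial$-lemma.

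For $r\geq2$ the local structure is described by formality, cf.\ \cite{GM88,Sim92,Wan13}. Globally much less is known, apart from the case of rank two, for which we refer to \cite{CS08,Tra26}. The basic general result is the ubiquity theorem.

\begin{thm}[Simpson {\cite[Theorem 3]{Sim92}}, Mochizuki \cite{Moc06}]\label{ubiq}
Every complex local system on a smooth quasi-projective variety can be deformed to a complex variation of Hodge structure.
\end{thm}

\noindent This statement carries no arithmetic information: in rank one it only provides a unitary character. Let us say that a local system is \emph{of rational Hodge type} if it is a direct factor of $W\otimes\CC$, where $W$ is a polarizable $\Q$-variation of Hodge structure. Simpson proved that \emph{rigid} local systems have this property \cite[Theorem 5]{Sim92}. Rigidity is essential in his argument, because it lets one apply Theorem \ref{ubiq} to all Galois conjugates without moving any of them.
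\smallskip

\noindent Our main result requires no rigidity. The case $k=0$ of \eqref{loci} is allowed, so it covers $\MB(X,r)$ itself.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold, and let $Z$ be an irreducible component of a locus $\Sigma^i_k(X,r)$, or of a finite intersection of such loci.
\begin{enumerate}
\item[\rm (1)] The variety $Z$ is defined over a CM field, and it contains a local system of rational Hodge type.
\item[\rm (2)] If $Z$ is smooth and consists of irreducible local systems, then those of rational Hodge type are Zariski dense in $Z$.
\item[\rm (3)] Let $X$ be a fiber of a smooth proper family of K\"ahler manifolds over a connected, simply connected manifold. Then {\rm (1)} and {\rm (2)} hold for local systems which are of rational Hodge type on all the fibers at once.
\end{enumerate}
\end{thm}

\noindent By (3) these local systems, like torsion characters, do not depend on the complex structure. Next we treat open varieties, where Theorem \ref{ubiq} also holds over $\Q$.

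\begin{thm}\label{open}
Let $U$ be a smooth quasi-projective variety. Every complex local system $V$ on $U$ can be deformed to one of rational Hodge type. If $V$ has quasi-unipotent monodromy at infinity, this can be done through local systems $V'$ having the same eigenvalues at infinity as $V$ and satisfying $\dim H^i(U,V')\geq\dim H^i(U,V)$ for all $i$.
\end{thm}

Budur--Wang \cite{BW20b} and Esnault--Kerz \cite{EK23} proposed that the role of torsion points should be played by local systems of geometric origin. Landesman--Litt \cite{LL24} showed that these need not be dense. Combining their use of isomonodromy with the classification in \cite{LT14}, we find that a component may contain none at all. Thus $\Q$ cannot be replaced by $\Z$ in the two theorems above.

\begin{thm}\label{integral}
There exist a smooth projective threefold $X$ and a connected component $Z$ of $\MB(X,2)$ with the following properties. The local systems of rational Hodge type are Zariski dense in $Z$, but no point of $Z$ is a direct factor of a polarizable $\Z$-variation of Hodge structure, or is of geometric origin.
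\end{thm}

\noindent Finally, we consider the problem of describing the germs of representation varieties, which is one of the motivations of \cite{CDHP25,CDHP26}. In the compact case these germs are quadratic cones, by \cite{GM88,Sim92}. We show that the cones have no moduli and satisfy an arithmetic constraint.

\begin{thm}\label{germs}
Let $X$ be a compact K\"ahler manifold and let $r\geq1$. The germs of the scheme $\Hom(\pi_1(X),\GL_r)$ at semisimple complex representations fall into finitely many analytic isomorphism classes. Each of them is a quadratic cone defined over a CM field.
\end{thm}

\medskip

We now outline the proof of Theorem \ref{main}. We need a point of $Z$ all of whose Galois conjugates are variations of Hodge structure, that is, fixed points of the circle action on $\MB(X,r)$. This action is transcendental, and being fixed is a closed condition of positive codimension. Our strategy is to reach a situation where it is an \emph{open} condition on the real points of an algebraic variety.
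\begin{itemize}
\item The element $-1$ of the circle acts by $\tau:V\mapsto \ol V^\vee$. This is the complex conjugation of a $\Q$-form of $\MB(X,r)$. In this form, $Z$ is defined over a totally real field.
\item We replace $Z$ by a minimal closed subset all of whose conjugates are stable under the circle. After splitting the local systems into irreducible summands, such a subset is smooth and hyperk\"ahler.
\item At a minimum of the energy the circle acts on the tangent space with weights $0$ and $1$ only. Near such a point, every fixed point of $\tau$ is therefore fixed by the whole circle.
\item Moret-Bailly's theorem \cite{MB89} gives a totally real point lying in these open sets at all the real places.
\end{itemize}
The Morse theory of the energy is Hitchin's \cite{Hit87}, and the hyperk\"ahler structure in higher dimensions is due to Fujiki \cite{Fuj91}. For punctured spheres, compact components consisting of variations of Hodge structure were studied by Deroin--Tholozan \cite{DT19} and Tholozan--Toulisse \cite{TT21}. For Theorem \ref{open} we restrict to a curve and use Katz's middle convolution \cite{Kat96} to remove the Jordan blocks at infinity. This reduces the problem to a compact curve. We do not treat non-algebraic open K\"ahler manifolds.

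\tableofcontents

\section*{Notations and conventions}
\begin{itemize}
\item Manifolds carrying local systems are connected. Algebraic subsets have their reduced structure and are identified with their complex points.
\item For $\mathbf r=(r_1,\dots,r_m)$ we put $\MB(X,\mathbf r):=\prod_j\MB(X,r_j)$. This is an affine variety over $\Q$, embedded in an affine space by finitely many traces. Operations on tuples of local systems are performed entry by entry. A tuple is \emph{irreducible} if all its entries are.
\item An automorphism $\sigma\in\Aut(\CC)$ acts on local systems through the entries of their monodromy matrices; it does not act on $X$. We write $\tau(V):=\ol V^\vee$.
\item VHS stands for polarizable variation of Hodge structure. A polarization of a $\CC$-VHS $\bigoplus_p E^p$ is a flat Hermitian form for which the $E^p$ are orthogonal and definite of sign $(-1)^p$.
\end{itemize}

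\section{The circle action}

\subsection{Preliminaries}
Let $X$ be a compact K\"ahler manifold, and let $(E,D)$ be the flat bundle of a local system $V$. A Hermitian metric $h$ on $E$ gives a decomposition
\[
D=\nabla+\Psi,\qquad \Psi=\theta+\theta^*,
\]
where $\nabla$ is unitary and $\theta$ has type $(1,0)$. The metric is \emph{harmonic} if
\begin{equation}\label{harm}
\langle\Psi,\nabla\eta\rangle=0\qquad\text{for every Hermitian endomorphism $\eta$ of $E$,}
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the real part of the $L^2$ product. We use the following results.

\begin{thm}[{\cite{Cor88}, \cite[\S1, Lemma 2.2 and Corollary 4.2]{Sim92}}]\label{NAH}
\
\begin{enumerate}
\item[\rm (a)] A harmonic metric exists if and only if $V$ is semisimple. It is unique up to flat automorphisms, and it minimizes $\|\theta\|^2$.
\item[\rm (b)] If $h$ is harmonic and $t\in S^1$, then $D_t:=\nabla+t\theta+\bar t\theta^*$ is flat and $h$ is harmonic for it. This defines an action $V\mapsto t\cdot V$ of $S^1$ on $\MB(X,r)$, which depends only on the complex structure of $X$ and commutes with direct sums and duals.
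\item[\rm (c)] The fixed points of this action are the local systems underlying a $\CC$-VHS.
\item[\rm (d)] We have $H^\bullet(X,t\cdot V)\simeq H^\bullet(X,V)$. The graded Lie algebras $H^\bullet(X,\End(t\cdot V))$ and $H^\bullet(X,\End V)$ are isomorphic.
\end{enumerate}
\end{thm}

\noindent In (d), both sides are computed by Dolbeault complexes, and these are identified by multiplying $(p,q)$-forms by $t^p$. The connection $\nabla-\Psi$ is adjoint to $\nabla+\Psi$ with respect to $h$, so
\begin{equation}\label{minusone}
(-1)\cdot V=\tau(V).
\end{equation}
The \emph{energy} of $V$ is $\cE(V):=\|\theta\|^2$, computed with a harmonic metric. The energy of a tuple is the sum of the energies of its entries. The next two lemmas are standard, and we recall their proofs.

\begin{lemme}\label{compact}
The energy is a proper continuous function on $\MB(X,\mathbf r)$. The circle action is continuous, and each orbit map $t\mapsto t\cdot V$ is real analytic.
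\end{lemme}

\begin{proof}
We view harmonic metrics as equivariant harmonic maps $\widetilde X\to\GL_r(\CC)/U(r)$. Bochner's formula gives $\sup|\Psi|^2\leq C\cE(V)$. Hence a bound on the energy bounds every trace of the monodromy.

Now let $V_n\to V$. By Kempf--Ness theory the $V_n$ are given by a relatively compact sequence of semisimple representations. These admit equivariant maps of bounded energy, so $\cE(V_n)$ is bounded. The harmonic maps are therefore uniformly Lipschitz. We normalize their value at a base point. By elliptic regularity, a subsequence converges smoothly on compact sets to an equivariant harmonic map. The limit representation is semisimple and has the traces of $V$, so it is $V$. Along this subsequence $\cE(V_n)\to\cE(V)$ and $t\cdot V_n\to t\cdot V$, uniformly in $t$. This proves continuity, and properness follows. Finally, $D_t$ depends analytically on $t$, hence so does its monodromy.
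\end{proof}

\begin{lemme}\label{smooth}
A smooth family of irreducible local systems is locally represented by a smooth family of flat connections on a fixed Hermitian bundle $(E,h)$, such that $h$ is harmonic for all of them. The same holds when the K\"ahler structure of $X$ varies smoothly as well.
\end{lemme}

\begin{proof}
The linearization of $\nabla^*\Psi=0$ with respect to the metric is a nonzero multiple of $D^*D$, acting on Hermitian endomorphisms. By irreducibility its kernel and cokernel are the constant scalars, to which $\nabla^*\Psi$ is always orthogonal. The implicit function theorem gives a smooth family of harmonic metrics. A smooth family of gauge transformations makes it constant.
\end{proof}

\subsection{Absolutely invariant sets}
Until the end of Section \ref{S-main} we fix a family $(X_b)_{b\in B}$ as in Theorem \ref{main}(3), where $B$ may be a point. The local systems on all fibers, and their cohomology groups, are identified with those on $X$. Each fiber defines its own circle action on $\MB(X,\mathbf r)$.

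\begin{defn}\label{abs}
A closed algebraic subset $Z\subset\MB(X,\mathbf r)$ is \emph{absolutely invariant} if, for every $\sigma\in\Aut(\CC)$, the set $\sigma Z$ is stable under all these circle actions. A point $V$ is \emph{totally Hodge} if $\{V\}$ is absolutely invariant.
\end{defn}

\noindent This is a variant of the absolute sets of \cite{Sim93}; see also \cite{Eys04,BBT24}.

\begin{lemme}\label{stab}
The loci $\Sigma^i_k(X,r)$ are absolutely invariant. So are intersections, connected components and irreducible components of absolutely invariant sets.
\end{lemme}

\begin{proof}
Betti numbers are unchanged by $\sigma$, and by the circle according to Theorem \ref{NAH}(d). The assertions on intersections and connected components are clear.

Since $\sigma$ maps irreducible components to irreducible components, it remains to see that a circle preserving $Z$ preserves each irreducible component $Z_1$. Let $V\in Z_1$ lie on no other component. The set of $t$ with $t\cdot V\in Z_1$ is real analytic and contains a neighborhood of $1$, so it is $S^1$. Such points $V$ are dense in $Z_1$, and we conclude by continuity.
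\end{proof}

\section{Technicalities I: minima of the energy}

In this section we work with the circle action of one fiber $X$. To lighten the notation we write the proofs for $\MB(X,r)$; for tuples one takes direct sums of all the spaces involved.

\subsection{The tangent space}
Fix a Hermitian bundle $(E,h)$. Every $\End E$-valued $1$-form can be written uniquely as
\[
u=a-a^*+\varphi+\varphi^*,\qquad a\in A^{0,1}(\End E),\quad \varphi\in A^{1,0}(\End E).
\]
We write $u=(a,\varphi)$. If $u$ is a variation of $D$, then $\varphi$ is the variation of $\theta$. Set $g:=\frac12\langle\cdot,\cdot\rangle$, so that $g(u,u)=\|a\|^2+\|\varphi\|^2$. We consider the $g$-isometries
\[
I(a,\varphi):=(\ii\,a,\ii\,\varphi),\qquad Ju:=\ii\,u,\qquad R_t(a,\varphi):=(a,t\varphi).
\]
We have $J(a,\varphi)=(\ii\,\varphi^*,-\ii\,a^*)$. It follows that, for $t=e^{\ii\vartheta}$,
\begin{equation}\label{quat}
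IJ=-JI,\qquad R_tI=IR_t,\qquad R_tJR_t^{-1}=e^{\vartheta I}J.
\end{equation}
These operators commute with unitary gauge transformations.

At an irreducible point $V=(E,D)$, the Zariski tangent space of $\MB(X,r)$ embeds in $H^1(X,\End V)$. We identify the latter with the space of $D$-closed forms orthogonal to the image of $D$. Its complex structure is $J$. We denote by $u^\flat$ the harmonic part of a $D$-closed form $u$, and we put
\[
O_D:=\{D\xi\mid \xi^*=-\xi\}.
\]

\begin{lemme}\label{tangent}
Consider a smooth path of flat connections for which $h$ is harmonic. Let $u$ be its derivative at the point $D$. Then $u-u^\flat\in O_D$. Moreover, the harmonic part of $R_tu$ with respect to $D_t$ is $R_tu^\flat$.
\end{lemme}

\begin{proof}
Write $u=\dot\nabla+\dot\Psi$ and let $\eta$ be Hermitian. Differentiating \eqref{harm} gives
\[
0=\langle\dot\Psi,\nabla\eta\rangle+\langle\Psi,[\dot\nabla,\eta]\rangle
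=\langle\dot\Psi,\nabla\eta\rangle+\langle\dot\nabla,[\Psi,\eta]\rangle=\langle u,D\eta\rangle.
\]
Applied to paths in the unitary gauge orbit of $D$, this also shows that $O_D$ is orthogonal to $D\eta$. Now write the Hodge decomposition $u=u^\flat+D\xi+D\eta$, with $\xi$ skew-Hermitian and $\eta$ Hermitian. Pairing with $D\eta$ we get $D\eta=0$, which is the first assertion.

Thus $u^\flat$ is the unique element of $u+O_D$ orthogonal to $O_D$. The form $R_tu$ is the derivative of the rotated path, so the same description applies to it. Since $R_t$ is an isometry and $R_t(D\xi)=D_t\xi$ for skew-Hermitian $\xi$, the second assertion follows.
\end{proof}

\subsection{Open sets of variations of Hodge structure}
The following statement is the key point of the proof.

\begin{proposition}\label{key}
Let $Z\subset\MB(X,\mathbf r)$ be a nonempty closed algebraic subset which is stable under the circle and consists of irreducible tuples.
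\begin{enumerate}
\item[\rm (1)] The singular locus of $Z$ is stable under the circle.
\item[\rm (2)] Assume that $Z$ is smooth, and let $N$ be the set where $\cE|_Z$ attains its minimum. Then $N$ is nonempty and compact, it is fixed pointwise by the circle, and it is open in the fixed locus $Z^\tau$ of $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Over the irreducible locus, the representation variety is a principal bundle over $\MB(X,r)$. So Lemma \ref{smooth} applies locally on $Z_{\rm reg}$. By Lemma \ref{tangent}, the map $V\mapsto t\cdot V$ from $Z_{\rm reg}$ to the ambient affine space is smooth, and its differential on harmonic forms is $R_t$. In particular it is an immersion.

It is also the restriction of a homeomorphism of $Z$. Hence for $V\in Z_{\rm reg}$ the set $Z$ is a smooth real submanifold near $t\cdot V$. Its tangent spaces are complex at the regular points of $Z$, and so everywhere by continuity. It is therefore a complex submanifold, and $t\cdot V\in Z_{\rm reg}$. This proves (1).

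We prove (2) in three steps. Note that $N$ is nonempty and compact by Lemma \ref{compact}.
\smallskip

\noindent $\bullet$ \emph{The tangent spaces of $Z$ are stable under $I$.} Both $T_VZ$ and $R_tT_VZ=T_{t\cdot V}Z$ are stable under $J$. For $t=\ii$ we have $R_t^{-1}JR_t=-IJ$ by \eqref{quat}. Thus $T_VZ$ is stable under $J$ and $IJ$, hence under $I$. In this way $g$ and $I$ define smooth tensors on $Z$.
\smallskip

\noindent $\bullet$ \emph{The critical points of $\cE|_Z$ are the fixed points.} Let $Y$ be the vector field on $Z$ generating the action. It is the harmonic part of $y:=(0,\ii\,\theta)$, and $y-Y\in O_D$. The function $\|\theta\|^2$ is gauge invariant, so its differential vanishes on $O_D$. For $u\in T_VZ$ we obtain
\begin{equation}\label{moment}
d\cE(u)=2g\big((0,\theta),u\big)=2g(y,Iu)=2g(Y,Iu).
\end{equation}
The last equality holds because $Iu\in T_VZ$ is harmonic. Hence $d\cE|_Z$ and $Y$ have the same zeros. In particular $N$ is fixed pointwise, and $N\subset Z^\tau$ by \eqref{minusone}.
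\smallskip

\noindent $\bullet$ \emph{At a point $V\in N$ the weights are $0$ and $1$.} The element $t=e^{\ii\vartheta}$ acts on $T_VZ$ by a map $L_t$, which is $R_t$ followed by a unitary gauge transformation. So $L_t$ satisfies the relations \eqref{quat}. As it commutes with $I$, there is a decomposition
\[
T_VZ=\bigoplus_{w\in\Z}T_w,\qquad L_t=e^{w\vartheta I}\ \text{ on } T_w.
\]
For $u\in T_w$ we have $L_tJu=e^{\vartheta I}Je^{w\vartheta I}u=e^{(1-w)\vartheta I}Ju$. Therefore
\begin{equation}\label{sym}
JT_w=T_{1-w}.
\end{equation}
The linearization of $Y$ at $V$ is $wI$ on $T_w$. By \eqref{moment}, the Hessian of $\cE$ on $T_w$ is $2wg$. Since $V$ is a minimum, $T_w=0$ for $w<0$. By \eqref{sym}, also $T_w=0$ for $w>1$.

We linearize the circle action near $V$. The fixed locus of $-1$ and that of the whole circle both correspond to $T_0$. Hence a connected neighborhood of $V$ in the manifold $Z^\tau$ consists of fixed points. By \eqref{moment} the energy is constant there, so this neighborhood is contained in $N$.
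\end{proof}

\begin{cor}\label{family}
In Proposition \ref{key}{\rm (2)}, assume that $Z$ is stable under the circle actions of all the fibers $X_b$. Then all of them fix $N$ pointwise.
\end{cor}

\begin{proof}
The set $N$ is a union of compact connected components of the manifold $Z^\tau$. By \eqref{minusone} each action commutes with $\tau$, so it preserves $N$. Locally on $B$ there is a smooth family of K\"ahler metrics, by Kodaira--Spencer. So by Lemma \ref{smooth} the actions on $N$ depend continuously on $b$.

The set of $b$ for which the action on $N$ is trivial is closed and nonempty. It is open by Newman's theorem: on a compact manifold, a circle action whose orbits all have sufficiently small diameter is trivial \cite[III.9]{Bre72}. Since $B$ is connected, the corollary follows.
\end{proof}

\section{Technicalities II: totally real points}

\subsection{The unitary form of the moduli space}
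Duality is an involution of $M:=\MB(X,\mathbf r)$ defined over $\Q$. Let $A^+$ and $A^-$ be its eigenspaces in the coordinate ring $\Q[M]$, and put
\[
M':=\operatorname{Spec}\big(A^+\oplus\ii\,A^-\big).
\]
This $\Q$-variety becomes equal to $M$ over $\Q(\ii)$, so $M'(\CC)=M(\CC)$. An automorphism $\sigma$ of $\CC$ acts on $M'(\CC)$ by
\begin{equation}\label{twist}
\sigma'V=\begin{cases}\sigma V&\text{if }\sigma(\ii)=\ii,\\ (\sigma V)^\vee&\text{otherwise.}\end{cases}
\end{equation}
In particular the complex conjugation of $M'$ is $\tau$. Since duality commutes with the circle actions, $\sigma'$ preserves the class of absolutely invariant sets.

\begin{lemme}\label{real}
An absolutely invariant set $Z$, viewed in $M'$, is defined over a totally real number field $k$. Viewed in $M$, it is defined over the CM field $k(\ii)$.
\end{lemme}

\begin{proof}
Let $k\subset\CC$ be the field of definition of $Z$ in $M'$. It is finitely generated over $\Q$, and the field of definition of $\sigma'Z$ is $\sigma(k)$. By \eqref{minusone} the set $\sigma'Z$ is stable under $\tau$. Hence $\sigma(k)\subset\R$ for all $\sigma\in\Aut(\CC)$. A transcendental number has a non-real conjugate, so $k$ is a totally real number field.
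\end{proof}

\noindent We will use the following case of Moret-Bailly's theorem.

\begin{thm}[{\cite[Th\'eor\`eme 1.3]{MB89}}]\label{MB}
Let $Z$ be a smooth, geometrically irreducible variety over a totally real number field $k$. For each embedding $v:k\to\R$ let $\Omega_v$ be a nonempty open subset of $(Z\otimes_v\R)(\R)$. Then there exist a finite totally real extension $k'/k$ and a point $z\in Z(k')$ such that $w(z)\in\Omega_{w|_k}$ for every embedding $w:k'\to\R$.
\end{thm}

\subsection{Construction of the rational structure}
The next argument is that of \cite[Theorem 5]{Sim92}. We include it since our local systems are not rigid.

\begin{lemme}\label{rational}
A totally Hodge local system $V$ is of rational Hodge type on each fiber $X_b$.
\end{lemme}

\begin{proof}
A connected group fixing a local system fixes its irreducible summands, so we may assume that $V$ is irreducible. By Lemma \ref{real} its traces lie in a CM field $K$. The $K$-span of its monodromy is a central simple $K$-algebra. It is split by a cyclotomic extension $F$ of $K$, which is again a CM field. Hence $V$ has a model $V_F$ over $F$.

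Since $\tau(V)=V$, there is a nonzero invariant sesquilinear form on $V_F$. Taking the Hermitian part of a suitable multiple, we obtain a nonzero invariant Hermitian form $\psi$. It is nondegenerate because $V_F$ is irreducible.

Fix a fiber, and choose one embedding $\sigma:F\to\CC$ in each conjugate pair. The local system $\sigma V$ underlies a $\CC$-VHS $\bigoplus_pE^p_\sigma$. By Schur's lemma its polarization is a real multiple of $\sigma\psi$. Shifting the index $p$ by one if necessary, we may assume that $\sigma\psi$ is a polarization. We give $E_\sigma^p$ the type $(p,-p)$, and we give its complex conjugate in $\bar\sigma V$ the type $(-p,p)$.

Let $W$ be $V_F$ regarded as a $\Q$-local system. Then $W\otimes\CC$ is the sum of the $\sigma V$ over all embeddings of $F$, and we have defined on it a real variation of Hodge structure of weight zero. The rational symmetric form $S:=\tr_{F/\Q}\psi$ satisfies
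\[
S(x,\bar y)=\sum_{\sigma:F\to\CC}\sigma\psi(x_\sigma,y_\sigma).
\]
So $S$ polarizes $W$, and $V$ is a direct factor of $W\otimes\CC$.
\end{proof}

\section{Jumping loci: proof of the main result}\label{S-main}

\begin{thm}\label{general}
Every nonempty absolutely invariant set $Z\subset\MB(X,\mathbf r)$ contains a totally Hodge point. If $Z$ is smooth, connected and consists of irreducible tuples, then such points are Zariski dense in $Z$.
\end{thm}

\begin{proof}
We begin with the second assertion. By Lemma \ref{real}, $Z\subset M'$ is a smooth, geometrically irreducible variety over a totally real field $k$. Let $v:k\to\R$ be an embedding and extend it to $\sigma\in\Aut(\CC)$. Then
\[
(Z\otimes_v\R)(\R)=(\sigma'Z)^\tau.
\]
The set $\sigma'Z$ is again smooth, absolutely invariant, and made of irreducible tuples. By Proposition \ref{key} and Corollary \ref{family}, there is a nonempty open subset $\Omega_v\subset(\sigma'Z)^\tau$ which is fixed pointwise by all the circle actions.

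We apply Theorem \ref{MB} and embed $k'$ in $\CC$ over $k$. This gives a point $V\in Z$ such that $\sigma'V$ lies in one of the sets $\Omega_v$, for every $\sigma\in\Aut(\CC)$. By \eqref{twist}, every $\sigma V$ is fixed by the circle actions. So $V$ is totally Hodge. Since $Z$ is smooth, each $\Omega_v$ is Zariski dense. Thus Theorem \ref{MB} applies to every dense Zariski open $k$-subvariety of $Z$, which proves density.
\smallskip

Now let $Z$ be arbitrary. Choose a point of $Z$ whose total number of irreducible summands is maximal, and let $\mathbf r'$ be the list of their ranks. Direct sum defines a morphism
\[
s:\MB(X,\mathbf r')\to\MB(X,\mathbf r)
\]
which commutes with $\Aut(\CC)$ and with the circle actions. So $s^{-1}(Z)$ is nonempty and absolutely invariant. By maximality it consists of irreducible tuples.

Let $Z_0$ be a minimal nonempty absolutely invariant subset of $s^{-1}(Z)$. It is connected by Lemma \ref{stab}. Its singular locus is absolutely invariant, by Proposition \ref{key}(1) applied to each $\sigma Z_0$ and each fiber. By minimality the singular locus is empty. The first part of the proof gives a totally Hodge point of $Z_0$, and its image under $s$ is the required point of $Z$.
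\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $Z$ is absolutely invariant by Lemma \ref{stab}. It is defined over a CM field by Lemma \ref{real}. The other assertions follow from Theorem \ref{general} and Lemma \ref{rational}.
\end{proof}

\section{Quasi-projective version}

Let $U$ be a smooth quasi-projective variety. In this section, \emph{quasi-unipotent} refers to the monodromy around the boundary divisors of a normal crossing compactification.

\subsection{Middle convolution and the circle action}
A local system $V$ on $\mathbb A^1\setminus\{s_1,\dots,s_m\}$ is given by its local monodromies $A_1,\dots,A_m$; we put $A_\infty:=(A_1\cdots A_m)^{-1}$. Let $\lambda\neq1$ be a root of unity, and let $L_\lambda$ be the rank one local system on $\CC^*$ with monodromy $\lambda$. The middle convolution $MC_\lambda(V)$ is the local system on the same curve whose fiber at $y$ is the first intersection cohomology of $\mathbb P^1$ with coefficients in $V(x)\otimes L_\lambda(y-x)$.

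\begin{thm}[{\cite[Chapters 2, 3 and 6]{Kat96}, \cite{DR00,DR07}}]\label{MC}
Let $V$ be irreducible and quasi-unipotent, of rank at least two.
\begin{enumerate}
\item[\rm (a)] $MC_\lambda(V)$ is irreducible and quasi-unipotent, and $MC_{\lambda^{-1}}(MC_\lambda(V))\simeq V$.
\item[\rm (b)] The Jordan forms of its local monodromies $B_1,\dots,B_m,B_\infty$ depend only on $\lambda$ and on those of $V$. For $j\leq m$, the map induced by $B_j$ modulo $\ker(B_j-1)$ is conjugate to $\lambda$ times the map induced by $A_j$ modulo $\ker(A_j-1)$. If $A_\infty$ is semisimple without eigenvalue $1$, then $B_\infty$ is semisimple.
\item[\rm (c)] There is a functor $C_\lambda$, where $C_\lambda(V)$ is a representation on $V^{\oplus m}$ whose matrices are polynomial in the $A_j$, such that $MC_\lambda(V)$ is the quotient of $C_\lambda(V)$ by a natural subspace
\[
\ker(\lambda A_1\cdots A_m-1)\oplus\bigoplus_j\ker(A_j-1).
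\]
The inverse operation in {\rm (a)} has the same description.
\end{enumerate}
\end{thm}

\noindent We also need the following results from the theory of tame harmonic bundles.

\begin{thm}\label{tame}
A semisimple quasi-unipotent local system $V$ on $U$ has a tame, purely imaginary pluriharmonic metric, unique up to flat automorphisms. The connections $D_t$ define a circle action on these local systems, with continuous orbit maps. Moreover:
\begin{enumerate}
\item[\rm (a)] The action commutes with direct sums, tensor products, duals, pull-backs and finite \'etale push-forwards. It preserves the conjugacy classes of the local monodromies. Its fixed points are the $\CC$-VHS.
\item[\rm (b)] $\dim H^i(U,t\cdot V)=\dim H^i(U,V)$ for all $i$ and $t$.
\item[\rm (c)] In the situation of Theorem \ref{MC}, we have $MC_\lambda(t\cdot V)\simeq t\cdot MC_\lambda(V)$.
\end{enumerate}
\end{thm}

\noindent The existence of the metric and (a) are in \cite{Sim90} for curves and in \cite{JZ97,Moc06,Moc07} in general. Quasi-unipotence implies that the residues of $\theta$ are nilpotent. Consequently the twistor $\mathcal D$-module of $V$ specializes, along the unit circle, to the local systems $t\cdot V$. Point (b) is then the strictness of the direct image of its localization along the boundary \cite{Moc15}. Point (c) is the direct image theorem for pure twistor $\mathcal D$-modules \cite{Sab05,Moc07}, applied to $V(x)\otimes L_\lambda(y-x)$ with $L_\lambda$ unitary; see \cite{DPS16} for the description of such direct images in terms of Higgs bundles.
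\smallskip

Definition \ref{abs} now makes sense for closed subsets of $\MB(U,\mathbf r)$ consisting of quasi-unipotent tuples. Formula \eqref{minusone} and Lemmas \ref{real} and \ref{rational} hold with the same proofs.

\subsection{Reduction to a compact curve}

\begin{lemme}\label{transfer}
Let $Z\subset\MB(U,\mathbf r)$ be absolutely invariant, and let $\Phi:Z\to\MB(U',\mathbf r')$ be a morphism with quasi-unipotent values. Assume the following.
\begin{itemize}
\item For every $\sigma\in\Aut(\CC)$, the map $\sigma\Phi\sigma^{-1}$ commutes with the circle actions.
\item For every $\gamma\in\pi_1(U)$, the eigenvalues of $\gamma$ on $V$ stay bounded when $\Phi(V)$ does.
\end{itemize}
Then $\Phi(Z)$ is absolutely invariant, and $V\in Z$ is totally Hodge whenever $\Phi(V)$ is.
\end{lemme}

\begin{proof}
By the second hypothesis $\Phi$ is a proper morphism of affine varieties, so it is finite. Its image is thus closed, and it is absolutely invariant by the first hypothesis. If $\sigma\Phi(V)$ is fixed by the circle, the orbit of $\sigma V$ is a connected subset of a finite fiber. So it is a point.
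\end{proof}

\begin{thm}\label{generalopen}
Every nonempty absolutely invariant set $Z\subset\MB(U,r)$ contains a totally Hodge point.
\end{thm}

\begin{proof}
We replace $Z$ several times, using Lemma \ref{transfer}. Each time, the conjugates of the operation $\Phi$ are operations of the same kind. So the first hypothesis of the lemma follows from Theorem \ref{tame}, and we only check the second.
\smallskip

\noindent $\bullet$ \emph{Reduction to the line.} We may assume $\dim U\geq1$. By the Lefschetz theorem there is a smooth curve $C\subset U$ such that $\pi_1(C)\to\pi_1(U)$ is onto. Choose a finite map $q:\ol C\to\mathbb P^1$, unramified over $\infty$, with $q^{-1}(\infty)\subset C$. After shrinking $C$ we get a finite \'etale map
\[
q:C\to U_1:=\mathbb A^1\setminus\{s_1,\dots,s_m\},\qquad m\geq2.
\]
Put $\Phi(V):=q_*(V|_C)$. The second hypothesis holds because $V|_C$ is a direct summand of $q^*\Phi(V)$. So we may assume that $U=U_1$ and that $A_\infty$ is trivial on $Z$.
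\smallskip

\noindent $\bullet$ \emph{Reduction to constant Jordan forms.} As in the proof of Theorem \ref{general}, we may replace $Z$ by a minimal nonempty absolutely invariant set of irreducible tuples. For each entry, the conditions $\operatorname{rank}(A_j-\alpha)^l\leq c$ define closed subsets, which are absolutely invariant by Theorem \ref{tame}(a). By minimality, the Jordan forms of all local monodromies are constant on $Z$.
\smallskip

\noindent $\bullet$ \emph{Removal of the Jordan blocks.} We consider absolutely invariant sets $Z$ of irreducible tuples with constant Jordan forms and with $A_\infty$ semisimple. Let $\nu$ be the sum of the ranks of the nilpotent parts of all the $A_j$, taken over all entries. We show that $\nu$ can be lowered if it is positive.

In that case some entry $V$ has, say at $s_1$, a Jordan block of size at least two. In particular $V$ has rank at least two. We tensor this entry by a fixed character of finite order, so that this block has eigenvalue $1$ and $A_\infty$ has no eigenvalue $1$. This is possible since $m\geq2$, and Lemma \ref{transfer} clearly applies to this operation.

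Next we choose a root of unity $\lambda\neq1$ such that $\lambda^{-1}$ is not an eigenvalue of $A_1,\dots,A_m$. Let $\Phi$ replace the entry $V$ by $MC_\lambda(V)$. The subspaces in Theorem \ref{MC}(c) have constant dimension over $Z$. So the traces of $MC_\lambda(V)$ are regular functions on $Z$, and $\Phi$ is a morphism.

Put $V':=MC_\lambda(V)$. Then $V$ is a quotient of $C_{\lambda^{-1}}(V')$. The traces of the latter are invariant regular functions of the monodromy of $V'$, so they stay bounded when $V'$ does. This gives the second hypothesis of Lemma \ref{transfer}.

By Theorem \ref{MC}, the set $\Phi(Z)$ again consists of irreducible tuples with constant Jordan forms, semisimple at infinity. By the choice of $\lambda$, the map induced by $B_j$ modulo $\ker(B_j-1)$ has no eigenvalue $1$. Hence $B_j$ is the direct sum of this map and an identity matrix. Each Jordan block of $A_j$ with eigenvalue $1$ has therefore been shortened by one, while the other blocks keep their size. So $\nu$ has decreased.
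\smallskip

\noindent $\bullet$ \emph{Conclusion.} After finitely many steps $\nu=0$. All local monodromies then have finite order, dividing a fixed integer $n$. Let $C'$ be the compact curve obtained by adjoining the $n$-th roots of the functions $x-s_j$. The pull-backs of our local systems extend to $C'$, and this defines a morphism $\Phi:Z\to\MB(C',\mathbf r')$. The second hypothesis of Lemma \ref{transfer} holds because a power of each loop lifts to $C'$. Theorem \ref{general}, applied to $\Phi(Z)$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Assume first that $V$ is quasi-unipotent. Consider the representations with the same eigenvalues at infinity as $V$ and with Betti numbers at least those of $V$. They form a closed, conjugation invariant subset of $\Hom(\pi_1(U),\GL_r)$. Let $\mathcal R$ be its connected component containing $V$.

The image of $\mathcal R$ in $\MB(U,r)$ is closed, and it is a connected component of the set of semisimple local systems satisfying the same conditions. It is absolutely invariant by Theorem \ref{tame}(a) and (b). By Theorem \ref{generalopen} and Lemma \ref{rational}, $\mathcal R$ contains a local system of rational Hodge type.

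In general, quasi-unipotent representations are Zariski dense in $\Hom(\pi_1(U),\GL_r)$, by the theorem of Esnault--Kerz \cite{EK23}. So $V$ can first be deformed to one of them.
\end{proof}

\section{Integral version: a counterexample}

Let $\gamma_1,\dots,\gamma_4$ be the standard generators of the fundamental group of the sphere with four punctures, with $\gamma_1\gamma_2\gamma_3\gamma_4=1$. For $a\in\CC^4$, let $S_a$ be the variety of ${\rm SL}_2(\CC)$-characters with $\tr\gamma_j=a_j$. The traces of the simple loops $\gamma_1\gamma_2$, $\gamma_2\gamma_3$, $\gamma_1\gamma_3$ embed it in $\CC^3$ as Fricke's cubic surface, which is irreducible. The pure mapping class group acts on $S_a$.

\begin{thm}[{\cite[Theorem 1]{LT14}}]\label{LT}
For $a$ outside a proper algebraic subset of $\CC^4$, the pure mapping class group has no finite orbit on $S_a$.
\end{thm}

\noindent Indeed, the coefficients of the cubic give a dominant map from $\CC^4$ to $\CC^4$. In the list of \cite{LT14}, the four families of finite orbits depend on at most three parameters, and all other finite orbits occur on finitely many cubics.

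\begin{proof}[Proof of Theorem \ref{integral}]
Consider the points $a$ with $a_j=\zeta_j+\zeta_j^{-1}$, where $\zeta_j$ is a root of unity of order $m_j\geq3$. They are Zariski dense in $\CC^4$. We choose one for which $S_a$ is smooth, contains no reducible representation, and has no finite orbit. Put
\[
\Gamma:=\langle\gamma_1,\dots,\gamma_4\mid\gamma_j^{m_j}=\gamma_1\gamma_2\gamma_3\gamma_4=1\rangle.
\]
The characteristic polynomials of the $\gamma_j$ are locally constant on the rank two character variety of $\Gamma$. Hence $Z:=S_a$ is one of its connected components.

Let $\Gamma'\subset\Gamma$ be a torsion-free normal subgroup of finite index, with quotient $G$. Each point $s$ of the Teichm\"uller space $\mathcal T$ of the four-punctured sphere gives a ramified $G$-cover $C_s\to\mathbb P^1$, where $C_s$ is a compact hyperbolic curve with fundamental group $\Gamma'$. By Serre's construction there is a simply connected smooth projective surface $P$ with a free action of $G$. The threefold $X_s:=(C_s\times P)/G$ is smooth and projective, with fundamental group $\Gamma$. By Theorem \ref{main}(2), local systems of rational Hodge type on $X_s$ are Zariski dense in $Z$.

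For a fixed semisimple representation of $\Gamma'$, the set of $s\in\mathcal T$ such that it underlies a $\CC$-VHS on $C_s$ is real analytic. Indeed, harmonic metrics depend real analytically on $s$; cf.\ \cite[\S12]{Sim97}. There are only countably many representations over $\ol\Q$. So we can choose $s_0$ such that each of them which is a $\CC$-VHS on $C_{s_0}$ is a $\CC$-VHS on all the curves $C_s$. We put $X:=X_{s_0}$.

Suppose that $V\in Z$ is a direct factor of a $\Z$-VHS on $X$, or only on a dense Zariski open subset; the latter case includes geometric origin. Then the traces of $V$ are integers of a number field $K$. Every $\sigma V$ is also such a direct factor, so it underlies a $\CC$-VHS \cite[1.13]{Del87}. This variation extends to $X$, since the local monodromies are trivial. By the choice of $s_0$, every $\sigma V$ is a $\CC$-VHS on every $C_s$.

By Griffiths' Schwarz lemma, the Higgs field of a rank two $\CC$-VHS is bounded with respect to the hyperbolic metric by a universal constant; cf.\ \cite{Del87}. Let $\gamma$ be an essential simple loop on the four-punctured sphere, and let $\ell_s(\gamma)$ be its length in the hyperbolic orbifold $C_s/G$. The spectral radius of $\gamma$ on $\sigma V$ is then at most $e^{c\ell_s(\gamma)}$, with $c$ independent of $s$. Pinching $\gamma$ makes $\ell_s(\gamma)$ tend to zero, and we obtain
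\[
|\sigma(\tr V(\gamma))|\leq2\qquad\text{for all }\sigma.
\]
Only finitely many integers of $K$ satisfy this condition. The coordinates of every point in the mapping class group orbit of $V$ are traces of essential simple loops on $V$. So this orbit is finite, contrary to the choice of $a$.
\end{proof}

\section{Further results concerning germs of representation varieties}

Let $X$ be a compact K\"ahler manifold. For a semisimple local system $V$ we consider the graded Lie algebra $\mathfrak h(V):=H^\bullet(X,\End V)$. By \cite{GM88} and \cite[Corollary 2.4]{Sim92}, the germ of $\Hom(\pi_1(X),\GL_r)$ at $V$ is the product of the cone
\[
\{u\in\mathfrak h^1(V)\mid[u,u]=0\}
\]
with an affine space of dimension $r^2-\dim\mathfrak h^0(V)$. So Theorem \ref{germs} is a consequence of the following statement.

\begin{proposition}
As $V$ runs through $\MB(X,r)$, the graded Lie algebras $\mathfrak h(V)$ fall into finitely many isomorphism classes. Each of them is defined over a CM field.
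\end{proposition}

\begin{proof}
A triangulation of $X$ bounds the dimensions of the spaces $\mathfrak h^i(V)$, so we may fix them. Let $\mathcal A$ be the affine $\Q$-space of graded brackets on a graded vector space with these dimensions. A product of general linear groups acts on $\mathcal A$, and its orbits are the isomorphism classes. By Rosenlicht's theorem on generic quotients and noetherian induction, there is a map
\[
f:\mathcal A(\CC)\to\CC^n
\]
whose fibers are the orbits and whose graph is constructible over $\Q$. In particular $f$ commutes with $\Aut(\CC)$.

Put $F(V):=f(\mathfrak h(V))$, so that $F(\sigma V)=\sigma F(V)$. Minus the transpose identifies $\End V$ and $\End V^\vee$ as local systems of Lie algebras. Together with \eqref{minusone} and Theorem \ref{NAH}(d), this gives
\[
\ol{F(V)}=F(\ol V)=F(\tau(V))=F((-1)\cdot V)=F(V).
\]
Simplicial cochains and their cup products are polynomial in the monodromy, and semisimplicity is a constructible condition. Hence the image of $F$ is a constructible subset of $\CC^n$. It is contained in $\R^n$, so it is finite. This proves the first assertion.

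The image of $F$ is stable under $\Aut(\CC)$. So the coordinates of $F(V)$ generate a totally real number field $k$. The orbit $f^{-1}(F(V))$ is a smooth, geometrically irreducible variety over $k$. We extend it to $k(\ii)$ and take the Weil restriction back to $k$. The resulting variety is smooth, geometrically irreducible, and has points at every real place. By Theorem \ref{MB} it has a point over a totally real field $k'$. This is a model of $\mathfrak h(V)$ over the CM field $k'(\ii)$.
\end{proof}

\end{document}
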